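# The polynomial-time rate of heavy-tailed covariance estimation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We estimate a covariance matrix of effective rank $r$ in operator norm, with confidence $1-e^{-t}$, assuming only bounded kurtosis. For every $\gamma>0$ we give a polynomial-time estimator with relative error
$$O\Big(r^{\gamma}\,\frac{\sqrt r+(rt)^{1/3}+r^{1/8}\sqrt t}{\sqrt n}\Big).$$
It also tolerates $t$ adversarial outliers. The factor $r^{1/8}$ disappears if the kurtosis bound has a sum-of-squares proof. Under the planted sparse vector conjecture, the term $(rt)^{1/3}$ is necessary for every polynomial-time estimator, even without outliers. Conditionally on that conjecture, this determines the exponent of the best polynomial-time rate for all $t\le r^{5/4}$, and for all $t$ in the certifiable case. Along the way we improve the polynomial-time approximation factor for the $2\to4$ norm from $d^{1/8}$ to $d^{1/16+\gamma}$.

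## 1. Introduction

Let $X\in\mathbb R^d$ have mean $\mu$, covariance $\Sigma$, and kurtosis at most $K$:
$$\mathbb E\langle X-\mu,v\rangle^4\le K\,(v^\top\Sigma v)^2\qquad\text{for all }v.\tag{1}$$
Write $r(\Sigma)=\operatorname{tr}\Sigma/\|\Sigma\|$ for the effective rank. From $n$ independent copies of $X$ we want to estimate $\Sigma$ in operator norm, with failure probability $e^{-t}$.

### Previous results

In this summary $K$ and $\|\Sigma\|$ are constants and $r=r(\Sigma)$.

* Without computational limits, the Gaussian rate $\sqrt{(r+t)/n}$ is attainable. Mendelson and Zhivotovskiy [MZ] proved this up to a logarithm. Abdalla and Zhivotovskiy [AZ] and Oliveira and Rico [OR] removed the logarithm and allowed outliers. These estimators are not known to be efficiently computable.
* Minsker and Wei [MW] gave an efficient estimator with rate $\sqrt{r(t+\log d)/n}$, and pointed out the gap to the Gaussian rate.
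* Cherapanamjeri, Hopkins, Kathuria, Raghavendra and Tripuraneni [CHKRT] obtained $\tilde O(d^{3/4}/\sqrt n)$ at $t=r=d$, assuming a sum-of-squares (SoS) certificate for the eighth moments. They asked whether $3/4$ is optimal in polynomial time, and gave evidence that median-of-means methods cannot improve it.
* For Gaussian and sub-Gaussian data with an $\eta$ fraction of outliers, Diakonikolas, Hopkins, Pensia and Tiegel [DHPT] obtained small constant error from $\tilde O(d^{1+\gamma}+\eta^2d^{2+\gamma})$ samples.
* Hopkins and Tiegel [HT] showed that fourth moments can always be certified within a factor $\sqrt d$. This gives a $d^{1/8}$-approximation of the $2\to4$ norm. It also gives covariance error $d^{1/4}\sqrt\eta$ when the uncorrupted sample itself satisfies (1).

The last two covariance results hold in the stronger, affine-invariant version of the operator norm.

### New results

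Say that (1) is *certifiable* if $K^2(v^\top\Sigma v)^4-(\mathbb E\langle X-\mu,v\rangle^4)^2$ is a sum of squares of polynomials in $v$. This holds if the difference of the two sides of (1) is a sum of squares. It also holds under the assumption of [CHKRT].

**Theorem 1 (estimator).** Fix $\gamma>0$. There is a polynomial-time estimator with the following guarantee. It receives an integer $t\ge1$, numbers $r\ge\max\{2,r(\Sigma)\}$ and $\sigma\ge\sqrt K\|\Sigma\|$, and $n\ge2$ independent samples satisfying (1). An adversary may have replaced any $t$ of the samples. With probability at least $1-e^{-t}$,
$$\|\widehat\Sigma-\Sigma\|\le C_\gamma\,\sigma\,r^\gamma\;\frac{\sqrt r+(rt)^{1/3}+r^{1/8}\sqrt t}{\sqrt n}.$$
If (1) is certifiable, the factor $r^{1/8}$ can be deleted.

The lower bound rests on the planted sparse vector problem. Let $u$ be uniform on the unit sphere. We observe
$$y_i=(I-uu^\top)g_i+\beta_i\rho^{-1/2}g_i'\,u,\qquad i\le m,\tag{2}$$
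where $g_i\sim N(0,I_d)$, $g_i'\sim N(0,1)$ and $\beta_i\sim\mathrm{Bernoulli}(\rho)$ are independent.

**Hypothesis PSV.** Let $\rho=d^{-c_1}$ and $m=\lfloor d^{c_2}\rfloor$, with constants $c_1>0$ and $1<c_2<2-2c_1$. No randomized polynomial-time algorithm finds a unit vector $\hat u$ with $|\langle\hat u,u\rangle|\to1$ in probability.

Recovering $u$ also recovers the sparse vector $(\langle y_i,u\rangle)_{i\le m}$. Mao and Wein [MaW] conjecture that this is hard when $m\ll(d\rho)^2$. They prove that low-degree polynomials cannot even detect the planted vector in that regime.

**Theorem 2 (lower bound).** Assume PSV. Fix $a\in(1/2,2)$, $\omega\ge2(1+a)/3$ and $\gamma>0$. Put $t=\lceil d^a\rceil$ and $n=\lceil d^\omega\rceil$. No polynomial-time estimator achieves
$$\|\widehat\Sigma-\Sigma\|\le d^{-\gamma}(dt)^{1/3}/\sqrt n\quad\text{with probability at least }1-e^{-t}$$
for all large $d$ and all centered laws with $I\preceq\Sigma\preceq2I$ and certifiable kurtosis $K=18$. This holds even when no sample is corrupted.

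The lower bound $\sqrt{(d+t)/n}$ is classical and holds for Gaussian data. So, under PSV, for $t=d^a$ and $n$ a large enough power of $d$, the optimal exponent $e$ in a polynomial-time error bound $d^{e}/\sqrt n$ is
$$e(a)=\max\Big\{\frac12,\ \frac{1+a}3,\ \frac a2\Big\}.$$
This holds for $a\le5/4$ under (1) alone, and for all $a$ in the certifiable case. In particular, efficient estimators attain the Gaussian exponent up to confidence $1-e^{-\sqrt d}$, and lose it just beyond that point.

At the benchmark $t=r=d$, ignoring logarithms:

| Result | Assumption | Polynomial time | $\sqrt n\cdot$ error |
|---|---|---|---|
| [MZ, AZ, OR] | (1) | not known | $d^{1/2}$ |
| [MW] | (1) | yes | $d$ |
| [CHKRT] | certifiable eighth moments | yes | $d^{3/4}$ |
| Theorem 1 | (1) | yes | $d^{2/3+\gamma}$, optimal under PSV |

**Theorem 3 ($2\to4$ norm).** For every $\gamma>0$, the norm $\max_{\|v\|=1}\|Mv\|_4$ of a real matrix $M$ with $d$ columns can be approximated within a factor $d^{1/16+\gamma}$ in polynomial time.

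**What is not proved.** Theorem 1 loses a factor $r^\gamma$, and the exponent of its running time grows as $\gamma\to0$. Theorem 2 is conditional. Without certifiability, the two bounds do not match for $t>r^{5/4}$.

**Method.** As in [DHPT], we certify that no $t$ sample points carry much variance in any direction. With only four moments, there are two new obstacles.

1. The population moments have no certificate to start from. Section 3 builds one from an operator used in [HT] and the tensorization of hypercontractivity. The comparison of Frobenius norms there is inspired by [BKS].
2. Many pairs of sample points have large inner products. Section 5 charges these pairs to low-rank projections, and controls the projections by a recursion.

We also borrow the partial-transpose trick from tensor PCA [HSS] and Möbius inversion from [Pi]. The connection between planted sparse vectors and covariance estimation with outliers appears in [DHPT].

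## 2. Setting and certified inequalities

Norms are Euclidean for vectors and tensors, and operator norms for matrices. In Sections 2–5, $\nu$ is a finite measure on $\mathbb R^d$ such that
$$T(v):=\int\langle x,v\rangle^4d\nu\le(v^\top Sv)^2,\qquad 0\preceq S\preceq I,\quad \operatorname{tr}S\le r,\quad r\ge2.$$
Spectral decomposition and Cauchy–Schwarz give, for $Z,Z'\succeq0$,
$$\int(x^\top Zx)(x^\top Z'x)\,d\nu\le\operatorname{tr}(SZ)\operatorname{tr}(SZ').\tag{3}$$
In particular $\int\|x\|^4d\nu\le r^2$.

Consider the positive semidefinite operator $\mathcal M(Z)=\int(x^\top Zx)xx^\top d\nu$ on symmetric matrices. Let $E_\alpha$ be orthonormal eigenvectors for its positive eigenvalues $\lambda_\alpha$, so that $\sum_\alpha\lambda_\alpha\le r^2$. Put
$$\phi_\alpha(x)=\lambda_\alpha^{-1/2}x^\top E_\alpha x,\qquad B_\alpha=\lambda_\alpha^{1/2}E_\alpha,\qquad\Phi(h)=\sum_\alpha h_\alpha B_\alpha .$$
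The $\phi_\alpha$ are orthonormal in $L^2(\nu)$, and $B_\alpha=\int\phi_\alpha\,xx^\top d\nu$. On the support of $\nu$ we have $xx^\top=\sum_\alpha\phi_\alpha(x)B_\alpha$. Hence
$$\sum_\alpha B_\alpha ZB_\alpha=\int(x^\top Zx)\,xx^\top d\nu.\tag{4}$$

### Certified inequalities

Let $b_1,\dots,b_n$ be variables, and compute modulo $b_i^2=b_i$. For symmetric matrix polynomials, write $M\sqsubseteq_DM'$ if
$$M'-M=\sum_jU_j^\top U_j+\Big(t-\sum_ib_i\Big)\sum_jV_j^\top V_j,$$
where $U_j,V_j$ are matrix polynomials of degrees at most $D$ and $D-1$ respectively. This implies $M(b)\preceq M'(b)$ for every $b\in\{0,1\}^n$ with at most $t$ ones. We omit $D$ when it is bounded in terms of fixed parameters, all of which will depend only on $\gamma$.

The relation $\sqsubseteq$ is preserved by sums, by polynomial congruences, by tensoring with an identity, and by multiplication with a scalar sum of squares such as $b_i$ or $1-b_i$. We use two further facts.

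* If a univariate polynomial $q$ is nonnegative on $\mathbb R$, it is a sum of squares. So $q(M)\sqsupseteq0$ for symmetric $M$.
* By Lagrange's identity, $M^\top M\sqsubseteq\|M\|_F^2I$.

For a possibly rectangular $M$, write $[\![M]\!]\le\lambda$ if $M^\top M\sqsubseteq\lambda^2I$. These bounds multiply under products. They add under sums, with no growth in degree, because
$$\Big(\sum_j M_j\Big)^\top\Big(\sum_j M_j\Big)\sqsubseteq\sum_j M_j^\top M_j/p_j$$
for every positive probability vector $(p_j)$. A constant matrix has $[\![M]\!]\le\|M\|$. Also $[\![\operatorname{diag}(b)]\!]\le1$ and $[\![b^\top]\!]\le\sqrt t$.

For symmetric $M$ and $\lambda>0$,
$$[\![M^j]\!]\le\lambda^j\ \Longrightarrow\ [\![M]\!]\le\lambda\ \Longrightarrow\ M\sqsubseteq\lambda I.\tag{5}$$
These follow from $y^{2j}-\lambda^{2j}\ge j\lambda^{2j-2}(y^2-\lambda^2)$ and $y^2-\lambda^2\ge2\lambda(y-\lambda)$, valid for all real $y$.

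## 3. A certificate for the population

Write $p\le_{\rm sos}q$ if $q-p$ is a sum of squares. If $0\le_{\rm sos}p\le_{\rm sos}q$, then $p^j\le_{\rm sos}q^j$. Call $\nu$ *$(A,N)$-certified* if, as polynomials in $(h,v)$,
$$\|\Phi(h)v\|^{4N}\le_{\rm sos}A^{2N}\|h\|^{4N}\|v\|^{4N}.\tag{6}$$

**Proposition 4.**

(a) If $N\ge2$ is a power of two, then $\nu$ is $(r^{1/4+1/(2N)},N)$-certified.

(b) If $T(v)^2\le_{\rm sos}\|v\|^8$, then $\nu$ is $(1,2)$-certified.

*Proof.* Put $u=\Phi(h)v$ and $M_u=\int\langle x,u\rangle^2xx^\top d\nu$. Since $\|u\|^2=\sum_\alpha h_\alpha u^\top B_\alpha v$, Cauchy–Schwarz and (4) give
$$\|u\|^4\le_{\rm sos}\|h\|^2\,v^\top M_uv.\tag{7}$$

(b) The right side of (7) is $\le_{\rm sos}\frac12(T(u)+\|h\|^4T(v))$. Squaring gives
$$\|u\|^8\le_{\rm sos}\tfrac12T(u)^2+\tfrac12\|h\|^8T(v)^2\le_{\rm sos}\tfrac12\|u\|^8+\tfrac12\|h\|^8\|v\|^8,$$
which is (6).

(a) *Step 1: tensorization.* For $F\in(\mathbb R^d)^{\otimes j}$, let $f=\langle F,x_1\otimes\dots\otimes x_j\rangle$. Then $\|f\|_{L^4(\nu^j)}\le\|F\|$. Indeed, write $f=\sum_ef_e(x_1,\dots,x_{j-1})\,x_{j,e}$. Integrating over $x_j$ gives
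$$\|f\|_4^2\le\Big\|\sum_ef_e^2\Big\|_2\le\sum_e\|f_e\|_4^2,$$
and induction applies.

Define $\Phi_j(H)=\sum H_{\alpha_1\dots\alpha_j}B_{\alpha_1}\otimes\dots\otimes B_{\alpha_j}$. Then $\langle F',\Phi_j(H)F\rangle$ is the integral of $ff'$ against a function of $L^2(\nu^j)$-norm $\|H\|$. By Hölder's inequality,
$$\|\Phi_j(H)\|\le\|H\|.\tag{8}$$

*Step 2: a cycle tensor.* Apply $(v^\top Mv)^2\le_{\rm sos}\|v\|^2v^\top M^2v$ repeatedly. This gives
$$(v^\top M_uv)^N\le_{\rm sos}\|v\|^{2N-2}\|M_u^{N/2}v\|^2\le_{\rm sos}\|v\|^{2N}\operatorname{tr}M_u^N.$$
Now $\operatorname{tr}M_u^N=\langle F,u^{\otimes2N}\rangle$, where, with indices modulo $N$,
$$F=\int\prod_{i=1}^N\langle x_i,x_{i+1}\rangle\ \bigotimes_{i=1}^Nx_i^{\otimes2}\ d\nu^N.$$
Together with (7),
$$\|u\|^{4N}\le_{\rm sos}\big\langle\|v\|^{2N}\Phi(h)^{\otimes2N}F,\ \|h\|^{2N}v^{\otimes2N}\big\rangle.\tag{9}$$
Expanding the square shows that $\|F\|^2=\operatorname{tr}\mathcal K^N$, where
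$$\mathcal K=\iint\langle x,y\rangle^2\,xx^\top\otimes yy^\top\,d\nu\,d\nu\succeq0 .$$
By (3), $\mathcal K\preceq\int\|x\|^2xx^\top d\nu\otimes I\preceq rI$ and $\operatorname{tr}\mathcal K\le r^3$. Hence $\|F\|\le r^{N/2+1}$.

*Step 3: duality.* Let $\mathcal L$ be a linear functional on forms of degree $8N$ that is nonnegative on squares. Put $m=\mathcal L[\|h\|^{4N}\|v\|^{4N}]$. The matrix
$$\mathcal L\big[\|v\|^{4N}h^{\otimes2N}(h^{\otimes2N})^\top\big]$$
is positive semidefinite with trace $m$. Write it as $\sum_lH_lH_l^\top$. The $H_l$ are ordinary tensors, so (8) applies to them:
$$\mathcal L\big[\|v\|^{4N}\|\Phi(h)^{\otimes2N}F\|^2\big]=\sum_l\|\Phi_{2N}(H_l)F\|^2\le m\|F\|^2.$$
Cauchy–Schwarz for $\mathcal L$ in (9) now gives $\mathcal L[\|u\|^{4N}]\le m\|F\|$. The cone of sums of squares of a given degree is closed, so (6) holds with $A^{2N}=r^{N/2+1}$. ∎

**Proof of Theorem 3.** Let $\nu$ be the counting measure on the rows of $M$. Each $\Phi(h)$ is symmetric, so (4) gives
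$$\max_{\|h\|=\|v\|=1}\|\Phi(h)v\|^2=\max_{\|v\|=1}\sum_\alpha(v^\top B_\alpha v)^2=\|M\|_{2\to4}^4.$$
For fixed $N$, the least $A$ satisfying (6) is found by a semidefinite program of polynomial size. By rescaling and Proposition 4(a) with $S=I$,
$$\|M\|_{2\to4}^4\le A\le d^{1/4+1/(2N)}\|M\|_{2\to4}^4.$$
Take fourth roots and choose $N$ large. ∎

## 4. Concentration

In Sections 4 and 5, $x_1,\dots,x_n$ are i.i.d. and $\nu$ is $n$ times their common law. We assume in addition that
$$\|x_i\|^2\le R,\qquad1\le R\le\sqrt r.$$
Write $p\lesssim q$ for $p\le(C\log r)^Cq$. A claim holds *w.h.p.* if, for every fixed $c$, it holds with probability at least $1-r^{-c}$. Here $C$ may depend on $c$ and on the fixed parameters, but not on $n,d,t,r,R$ or $\nu$.

**Lemma 5.** Let $Z_i\succeq0$ be independent, with $\|Z_i\|\le\kappa$ and $\|\sum_i\mathbb EZ_i\|\le\kappa$. For $s\ge1$,
$$\mathbb P\Big(\Big\|\sum_iZ_i\Big\|\ge s\kappa\Big)\le8e^{-s}\kappa^{-1}\sum_i\mathbb E\operatorname{tr}Z_i.$$

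*Proof.* Take $\kappa=1$ and $M=\sum_i\mathbb EZ_i$. The matrix Chernoff estimate [Tr, Ch. 5] is $\mathbb E\operatorname{tr}e^{\sum Z_i}\le\operatorname{tr}e^{(e-1)M}$. Since $0\preceq M\preceq I$, it gives
$$\mathbb E\operatorname{tr}\big(e^{\sum Z_i}-I\big)\le(e^{e-1}-1)\operatorname{tr}M.$$
Apply Markov's inequality. ∎

By finite-dimensional compression, the lemma also holds for trace-class operators.

**Lemma 6.** Fix a set $U$ with $\nu(U)\le s$, where $1\le s\le R^2$. Let $J=\{i:x_i\in U\}$. W.h.p., $|J|\lesssim s$ and $\|\sum_{i\in J}x_ix_i^\top\|\lesssim R$.

*Proof.* By Cauchy–Schwarz, $\|\int_Uxx^\top d\nu\|\le\sqrt s\le R$. The trace of this matrix is at most $sR$. Apply Lemma 5 to the indicators and to the matrices. ∎

**Lemma 7.** Let $H(x,y)=H(y,x)^\top$ be a $d\times d$ matrix kernel on the support of $\nu$, and let $\kappa\ge1$. Suppose that:

1. $\|H(x,y)\|\le\kappa$ for all $x,y$;
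2. $\|\int H(x,y)H(x,y)^\top d\nu(y)\|\le\kappa^2$ for all $x$;
3. the integral operator $\mathcal H$ with kernel $H$ on $L^2(\nu;\mathbb R^d)$ has norm at most $\kappa$;
4. $\iint\|H\|_F^2\,d\nu\,d\nu\le4r^3$.

Then w.h.p. $\sum_{i\ne j}b_ib_jH(x_i,x_j)\sqsubseteq pI$ with $p\lesssim t\kappa$.

*Proof.* Let $G$ be the block matrix $(H(x_i,x_j)1_{i\ne j})_{ij}$. The sum equals $(b\otimes I)^\top G(b\otimes I)\sqsubseteq t\|G\|I$. So it suffices to show $\|G\|\lesssim\kappa$.

Let $(y_j)$ be an independent copy of the sample. The decoupling inequality [dlPM] states that, for Banach-valued kernels,
$$\mathbb P\Big(\Big\|\sum_{i\ne j}f_{ij}(x_i,x_j)\Big\|>s\Big)\le C\,\mathbb P\Big(C\Big\|\sum_{i\ne j}f_{ij}(x_i,y_j)\Big\|>s\Big).$$
The diagonal blocks contribute at most $\kappa$. It is therefore enough to bound $G'=(H(x_i,y_j))_{ij}$. Let $V(y)$ be the block column $(H(x_i,y))_i$, so that $G'G'^\top=\sum_jV(y_j)V(y_j)^\top$. We use Lemma 5 three times.

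First, fix $y$ and apply it to $V(y)^\top V(y)=\sum_iH(y,x_i)H(y,x_i)^\top$. Integrating the failure probability against $\nu$ gives
$$\mathbb P\big(\max_j\|V(y_j)\|^2\ge s\kappa^2\big)\le32r^3e^{-s}.$$

Second, put $\mathcal R_xf=\int H(x,y)f(y)\,d\nu(y)$. Then $\|\mathcal R_x\|\le\kappa$ and $\int\mathcal R_x^*\mathcal R_x\,d\nu=\mathcal H^2$. Hence
$$\Big\|\int V(y)V(y)^\top d\nu(y)\Big\|=\Big\|\sum_i\mathcal R_{x_i}^*\mathcal R_{x_i}\Big\|\le s\kappa^2,$$
except with probability $32r^3e^{-s}$.

Third, condition on $(x_i)$ satisfying this bound. Apply the lemma to the matrices $V(y_j)V(y_j)^\top1\{\|V(y_j)\|^2\le s\kappa^2\}$, and average the failure probability over $(x_i)$.

Altogether $\|G'\|\le s\kappa$ except with probability $96r^3e^{-s}$. Take $s=C\log r$. ∎

## 5. A certificate for the sample

Assume that $\nu$ is $(A,N)$-certified, with $A\ge1$ and $N$ fixed. Put
$$Y=\sum_ib_ix_ix_i^\top.$$

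**Proposition 8.** For every $\gamma>0$ there are $C$ and $D$, depending only on $\gamma$ and $N$, such that with probability at least $1/2$,
$$Y\sqsubseteq_DCr^\gamma\sqrt{r+tR+tA}\ I.$$

Adding zero coordinates, we may assume $d\ge r$. Set $L^2=r+tR+r^\gamma tA$. Define the *cost* of an orthogonal projection by
$$c(P)=\min\{1,(\operatorname{rank}P/R^2)^{1/4}\}.$$
Thus $c(I)=1$, and $c(P)\ge R^{-1/2}$ if $P\ne0$. The main step shows that conjugating by $Y$ multiplies the cost by at most about $L^2$.

### 5.1 One step

**Lemma 9.** Fix a projection $P\ne0$. W.h.p. there are numbers $p,q,q_{il}\ge0$ and projections $P_0,P_{il}$ such that
$$YPY\sqsubseteq pI+qP_0+\sum_ib_i\sum_lq_{il}P_{il}$$
and
$$p+q\,c(P_0)+t\max_i\sum_lq_{il}\,c(P_{il})\lesssim L^2c(P).\tag{10}$$
The number of nonzero projections is $\lesssim r^3$.

*Proof.* Call the left side of (10) the cost of the bound. If $c(P)=1$, replace $P$ by $I$. So either $P=I$, or $P$ has rank $s<R^2$. Put
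$$\tau=c(P),\qquad\zeta=\tau^2R.$$
Then $\zeta=R$ in the first case and $\zeta=\sqrt s$ in the second.

*Step 1: points with a large projection.* Let $J=\{i:\|Px_i\|^2>\zeta\}$. This set is empty if $P=I$. Otherwise the region defining it has measure at most $s^2/\zeta^2=s$, by (3).

Let $X_J$ have columns $x_i$, $i\in J$. Let $P_0$ project onto their span, and put $Y_J=X_J\operatorname{diag}(b_J)X_J^\top$. Since $Y_J=Y_JP_0$ and $[\![PY_J]\!]\le\|X_J\|^2$,
$$Y_JPY_J\sqsubseteq\|X_J\|^4P_0.$$
By Lemma 6 this has cost $\lesssim R^2\tau\le r\tau$. Moreover,
$$YPY\sqsubseteq2Y_JPY_J+2(Y-Y_J)P(Y-Y_J).$$
So we may replace the points of $J$ by zero and assume $\|Px\|^2\le\zeta$ on the support of $\nu$. This preserves independence and (3).

*Step 2: the diagonal.* Let $\Delta_P=\sum_i\|Px_i\|^2x_ix_i^\top$. By (3) and Lemma 5, w.h.p.
$$\|\Delta_P\|\lesssim\zeta R+\operatorname{tr}(SP)\le2r\tau.\tag{11}$$
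In the low-rank case we used $\zeta R=\tau^2R^2$ and $s=\tau^4R^2$.

*Step 3: heavy pairs.* Put $g(x,y)=x^\top Py$ and $g_{ij}=g(x_i,x_j)$. Call a pair $i\ne j$ *heavy* if $|g_{ij}|>\tau$, and set
$$\Gamma=\sum_{(i,j)\text{ heavy}}b_ib_jg_{ij}\,x_jx_i^\top.$$
For every $x$ in the support and every $w>0$,
$$\nu\{y:|g(x,y)|>w\}\le\zeta^2/w^4.\tag{12}$$
For $\tau\le w\le\sqrt\zeta$ the right side lies in $[1,R^2]$. So, conditionally on $x_i$, Lemma 6 applies to $\{j\ne i:|g_{ij}|>w\}$.

An index in a heavy pair has $\|x_i\|^2>\tau^2/\zeta=1/R$. The expected number of such indices is at most $r^2R^2\le r^3$, and w.h.p. their number is $\lesssim r^3$. Therefore the conclusions of Lemma 6 hold w.h.p. simultaneously for all $i$ and for the $O(\log r)$ values of $w$ used next.

Let $v$ be a formal vector and $z_i=\langle x_i,v\rangle$. For each level $w=2^l\tau<\sqrt\zeta$, $l\ge0$, consider the pairs with $w<|g_{ij}|\le2w$. For these use
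$$2b_ib_jg_{ij}z_iz_j\le|g_{ij}|\,(b_iz_j^2+b_jz_i^2).$$
The difference of the two sides is a square that is linear in $v$, so this is a certified matrix inequality. The contribution of the level to $\Gamma$ is thus
$$\sqsubseteq2w\sum_ib_i\sum_{j\ne i:\,|g_{ij}|>w}x_jx_j^\top\ \sqsubseteq\ \sum_ib_iq_{il}P_{il}.$$
Here $P_{il}$ projects onto the span of the points in the inner sum. Lemma 6 and (12) give $q_{il}\lesssim wR$ and $c(P_{il})\lesssim\tau/w$. So each level has cost $\lesssim tR\tau$.

The remaining heavy pairs have $|g_{ij}|>\sqrt\zeta$. By (12) they form a graph of maximum degree $\lesssim1$. For these use
$$2b_ib_jg_{ij}z_iz_j\le b_iz_i^2\|Px_i\|^2+b_jz_j^2\|Px_j\|^2,$$
where the difference is $\|b_iz_iPx_i-b_jz_jPx_j\|^2$. By (11) their total cost is $\lesssim r\tau$. Hence $\Gamma$ has a bound of cost $\lesssim L^2\tau$.

*Step 4: the remainder when $P$ has rank $s<R^2$.* Let
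$$H(x,y)=g(x,y)\,1\{|g(x,y)|\le\tau\}\,yx^\top.$$
Expanding the product gives
$$YPY\sqsubseteq\Delta_P+\Gamma+\sum_{i\ne j}b_ib_jH(x_i,x_j).$$
We check Lemma 7 with $\kappa=\tau R$. Condition 1 is immediate. By (3), the quantity in condition 2 is at most $R\zeta=\kappa^2$, and that in condition 4 is at most $r^3$. For condition 3, Cauchy–Schwarz and (3) give
$$|\langle f,\mathcal Hf\rangle|\le\Big(\iint_{Px\ne0}\frac{g(x,y)^2}{\|Px\|^2}\langle f(x),y\rangle^2\Big)^{1/2}\Big(\iint\|Px\|^2\langle x,f(y)\rangle^2\Big)^{1/2}\le\sqrt s\,\|f\|^2.$$
Since $\sqrt s=\tau^2R\le\kappa$, the lemma applies. It gives cost $\lesssim tR\tau$, which finishes this case.

*Step 5: the remainder when $P=I$.* The last estimate would now give $\sqrt r$, which is too large. We first split off the large eigenvalues of $\mathcal M$. Let $\phi^+(x)=(\phi_\alpha(x)1\{\lambda_\alpha>R\})_\alpha$, and put
$$Q_x^+=\Phi(\phi^+(x)),\qquad Q_x^-=xx^\top-Q_x^+,\qquad Y^\pm=\sum_ib_iQ^\pm_{x_i}.$$
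Then $Y^2\sqsubseteq2(Y^+)^2+2(Y^-)^2$. Also
$$\|\phi^+(x)\|^2\le R^{-2}\sum_\alpha\lambda_\alpha^2\phi_\alpha(x)^2=R^{-2}\int\langle x,y\rangle^4d\nu(y)\le1.$$
So $\|Q_x^+\|\le1$ by (8). As $Q_x^-$ is an orthogonal projection of $xx^\top$, we have $\|Q_x^-\|_F\le R$.

*The high part.* We have $Y^+=\Phi(h)$ with $h=\sum_ib_i\phi^+(x_i)$. The matrix $\int\phi^+\phi^{+\top}d\nu$ is a projection of rank at most $r^2$. By Lemma 5, w.h.p. $\|h\|^2\sqsubseteq t'$ with $t'\lesssim t$.

For a coordinate vector $e$, put $m_e=\sum_\alpha\|B_\alpha e\|^2$. Then $\sum_em_e\le r^2$ and $\|Y^+e\|^2\le_{\rm sos}m_e\|h\|^2$. Applying (6) a total of $j-1$ times gives
$$\|(Y^+)^je\|^{4N}\sqsubseteq\big(m_e(At')^j\big)^{2N}.$$
Take roots by (5) and sum over $e$. Terms with $m_e=0$ vanish. We get $\|(Y^+)^j\|_F^2\sqsubseteq r^2(At')^j$. By (5) again, $[\![Y^+]\!]\le r^{1/j}\sqrt{At'}$. With $j=\lceil2/\gamma\rceil$, the cost of $(Y^+)^2$ is $\lesssim r^\gamma tA$.

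*The low part.* By (3) and (4), for $Z\succeq0$,
$$\int Q_y^-ZQ_y^-\,d\nu(y)=\sum_{\lambda_\alpha\le R}B_\alpha ZB_\alpha\preceq\operatorname{tr}(SZ)\,I.\tag{13}$$
Put $H=H_1-H_2$, where
$$H_1(x,y)=Q_y^-Q_x^-,\qquad H_2(x,y)=g(x,y)\,1\{|g(x,y)|>1\}\,yx^\top.$$
Then
$$(Y^-)^2\sqsubseteq\sum_i(Q_{x_i}^-)^2+\Gamma+\sum_{i\ne j}b_ib_jH(x_i,x_j).$$
The first sum has norm $\lesssim r$, by (13) and Lemma 5. We check Lemma 7 for $H$ with $\kappa=4R$.

For condition 1, $\|H_1(x,y)-g(x,y)yx^\top\|\le2R+1$. Hence $\|H(x,y)\|\le3R+1\le4R$.

For each of $H_1$ and $H_2$, the quantity in condition 2 is at most $R^2$, and that in condition 4 is at most $r^3$. This follows from (13) for $H_1$ and from (3) for $H_2$. So both conditions hold for $H$.

For condition 3, the inequality $|g|1\{|g|>1\}\le g^2$ and symmetry give
$$|\langle f,\mathcal H_2f\rangle|\le\iint g(x,y)^2\langle f(x),y\rangle^2\,d\nu\,d\nu\le R\|f\|^2.$$
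For $H_1$, put $f_\alpha=\int\phi_\alpha f\,d\nu$ and $\Theta=\sum_{\lambda_\alpha\le R}B_\alpha\otimes f_\alpha\in(\mathbb R^d)^{\otimes3}$. Then
$$\langle f,\mathcal H_1f\rangle=\sum_{\lambda_\alpha,\lambda_\beta\le R}f_\alpha^\top B_\beta B_\alpha f_\beta=\sum_{i,j,k}\Theta_{ijk}\Theta_{jki}.$$
In absolute value this is at most $\|\Theta\|^2=\sum_{\lambda_\alpha\le R}\lambda_\alpha\|f_\alpha\|^2\le R\|f\|^2$, by Bessel's inequality.

Lemma 7 now gives cost $\lesssim tR$. This proves (10). ∎

### 5.2 Products of independent copies

Let $Y_1,\dots,Y_k$ be built from $k$ independent samples, with disjoint sets of variables. The constraint is that the sum of all the variables is at most $t$. This certifiably implies the constraint on each set.

**Lemma 10.** Fix $k$ and a projection $P$, and put $W=Y_1\cdots Y_k$. W.h.p., $W^\top PW\sqsubseteq pI$ with $p\lesssim\sqrt R\,L^{2k}c(P)$.

*Proof.* The case $P=0$ is trivial. For $k=0$, use $P\preceq I$ and $c(P)\ge R^{-1/2}$.

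For $k\ge1$, apply Lemma 9 to $Y_1PY_1$ and conjugate by $Y_2\cdots Y_k$. Conditionally on the first sample, the projections $I,P_0,P_{il}$ are fixed, and there are $\lesssim r^3$ nonzero ones. The induction hypothesis therefore holds for all of them w.h.p. Now use $\sum_ib_i\sqsubseteq t$ and (10). ∎

### 5.3 Proof of Proposition 8

Fix an integer $k\ge\max\{3,8/\gamma\}$. Put $C_i=b_ix_ix_i^\top$ and $\Delta=\sum_i\|x_i\|^2x_ix_i^\top$. By (11), $\|\Delta\|\lesssim r$ with probability at least $3/4$.

Any partial sum of the $C_i$ is the product of $b^\top\otimes I$ and a constant block column of norm at most $\|\Delta\|^{1/2}$. On this event we therefore have the crude bound
$$\Big[\!\Big[\sum_{i\in J}C_i\Big]\!\Big]\lesssim\sqrt{rt}\le\sqrt r\,L\qquad\text{for every }J.\tag{14}$$

*Distinct indices.* Color the indices independently and uniformly with $k$ colors. Let $Y_l$ be the sum of the $C_i$ of color $l$. Then
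$$U:=\sum_{i_1,\dots,i_k\text{ distinct}}C_{i_1}\cdots C_{i_k}=k^k\,\mathbb E_{\rm colors}\,Y_1\cdots Y_k.$$
Lemma 10 applies to each fixed coloring: pad each color class to $n$ points with independent points, and then set the new variables to zero. It gives $[\![Y_1\cdots Y_k]\!]\lesssim R^{1/4}L^k$, except with probability $r^{-k}$.

By Markov's inequality, with probability at least $3/4$ this fails for at most a fraction $4r^{-k}$ of the colorings. For those colorings use (14). Consequently there is a number $L_0\lesssim r^{1/k}L$ such that, with probability at least $1/2$,
$$[\![U]\!]\le L_0^k,\qquad\|\Delta\|\le L_0^2,\qquad[\![Y]\!]\le\sqrt r\,L_0.$$
We work on this event.

*Repeated indices.* For a partition $\pi$ of $\{1,\dots,k\}$, let $Y_\pi$ be the sum of $C_{i_1}\cdots C_{i_k}$ over all tuples that are constant on the blocks of $\pi$. By Möbius inversion, $Y^k-U$ is a linear combination of the $Y_\pi$ for which $\pi$ has at most $k-2$ singletons. The coefficients depend only on $k$.

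Give each non-singleton block an auxiliary tensor factor $\mathbb R^n$, which records its index from its first position to its last. This writes $Y_\pi$ as a product of $k$ matrices. Up to tensoring with identities, the matrix at a singleton is $Y$. At the first, an intermediate, and the last position of a larger block it is, respectively,
$$\sum_iC_i\otimes e_i^\top,\qquad\sum_iC_i\otimes e_ie_i^\top,\qquad\sum_iC_i\otimes e_i.$$
Each of these three is a product of $I\otimes\operatorname{diag}(b)$ and a constant matrix of norm at most $\|\Delta\|^{1/2}\le L_0$.

Suppose that $[\![Y]\!]\le qL_0$ with $q\ge1$. Then $[\![Y_\pi]\!]\le q^{k-2}L_0^k$ for these $\pi$, and so $[\![Y^k]\!]\le O_k(q^{k-2})L_0^k$. By (5), at a higher but still bounded degree,
$$[\![Y]\!]\le O_k(q^{1-2/k})\,L_0.$$
Start from $q=\sqrt r$ and repeat this $k^2$ times. Since $(1-2/k)^{k^2}\le1/k$, we reach $[\![Y]\!]\lesssim r^{2/k}L$. Finally,
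$$r^{2/k}L\le r^{3\gamma/4}\sqrt{r+tR+tA},$$
and the logarithmic factors are $O(r^{\gamma/4})$. Apply (5). ∎

## 6. The estimator: proof of Theorem 1

**Reductions.** Replace the observations by $(X_{2i-1}-X_{2i})/\sqrt2$. At most $t$ of these are corrupted. The clean ones are centered, with covariance $\Sigma$ and fourth moment
$$\tfrac12\mathbb E\langle X-\mu,v\rangle^4+\tfrac32(v^\top\Sigma v)^2.$$
So (1) and its certifiable version are preserved with $3K$ in place of $K$. After changing $n$ and $\sigma$ by constant factors, we may assume $\mu=0$.

We may also increase $t$ by a constant depending on $\gamma$. So we may assume $t>D$, and it suffices to obtain failure probability $5e^{-t}$.

Set
$$R=\max\big\{1,\min\{\sqrt r,\,(r^2/t)^{1/3}\}\big\},\qquad\bar x_i=\frac{X_i}{(\sigma^2n)^{1/4}},\qquad x_i=\bar x_i\,1\{\|\bar x_i\|^2\le R\}.$$
Let $\tilde x_i$ be the result of the same operations on the corrupted data. Let $\bar\nu$ and $\nu$ be $n$ times the laws of $\bar x_1$ and $x_1$. Both satisfy the assumptions of Section 2 with $S=\sqrt K\Sigma/\sigma$.

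By Proposition 4(a), $\nu$ is $(A,N)$-certified with $A=r^{1/4+\gamma}$ and $N=O_\gamma(1)$. Truncation decreases $T$ in the order $\le_{\rm sos}$. So in the certifiable case Proposition 4(b) allows $A=1$. Let $D$ and
$$\lambda=Cr^\gamma\sqrt{r+tR+tA},\qquad C\ge1,$$
be given by Proposition 8.

**Definition of the estimator.** Solve the following semidefinite program to within a factor $3/2$:
$$\text{minimize }\ell\quad\text{subject to}\quad w\in[0,1]^n,\quad\sum_i(1-w_i)\le3t,\quad\sum_iw_ib_i\tilde x_i\tilde x_i^\top\sqsubseteq_D\ell I.$$
With the resulting weights $\hat w$, output
$$\widehat\Sigma=\frac{\sigma}{\sqrt n}\sum_i\hat w_i\tilde x_i\tilde x_i^\top.$$

The program has size $(nd)^{O(D)}$. For fixed $w$, the least $\ell$ is by duality a maximum over linear functionals that are nonnegative on $\{M\sqsupseteq_D0\}$ and equal $1$ at $I$. These form a bounded spectrahedron that does not depend on the data. It has an explicit interior point: the normalized trace, averaged over all $b$ with at most $D$ ones. So the ellipsoid method solves the program in polynomial time.

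**The optimum is small with high confidence.** We use Talagrand's two-point inequality [Ta, Theorem 3.1.1]. If a set $\mathcal A$ has product measure at least $1/2$, then with probability at least $1-4\cdot2^{-j}$ there are $y,z\in\mathcal A$ such that $x_i\in\{y_i,z_i\}$ for all but at most $j$ indices.

Take $j=2t$, and let $\mathcal A$ be the event of Proposition 8. Let $w$ be the indicator of the uncorrupted indices with $x_i\in\{y_i,z_i\}$. Then $\sum_i(1-w_i)\le3t$, and
$$\sum_iw_ib_i\tilde x_i\tilde x_i^\top\sqsubseteq_D\sum_ib_iy_iy_i^\top+\sum_ib_iz_iz_i^\top\sqsubseteq_D2\lambda I.$$
So with probability at least $1-4e^{-t}$, the computed weights satisfy
$$\Big\|\sum_{i\in J}\hat w_i\tilde x_i\tilde x_i^\top\Big\|\le3\lambda\qquad\text{whenever }|J|\le t.\tag{15}$$

**Any such weights are accurate.** We compare with a clipped empirical process, as in [LM, OR]. Put $\theta=3\lambda/t$. For a unit vector $v$, let
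$$f_v(x)=\min\{\langle x,v\rangle^2,\theta\},\qquad c_i=\hat w_i\langle\tilde x_i,v\rangle^2.$$
By (15), fewer than $t$ of the $c_i$ exceed $\theta$, and these sum to at most $3\lambda$. Next, $|\min\{c_i,\theta\}-f_v(x_i)|$ is at most $(1-\hat w_i)\theta$ for uncorrupted $i$, and at most $\theta$ otherwise. Therefore
$$\Big|\sum_ic_i-\sum_if_v(x_i)\Big|\le3\lambda+4t\theta=15\lambda.\tag{16}$$

Let $Z=\sup_{\|v\|=1}|\sum_if_v(x_i)-\int f_v\,d\nu|$. Symmetrization and contraction give $\mathbb EZ\le4\,\mathbb E\|\sum_i\varepsilon_ix_ix_i^\top\|$, with independent random signs $\varepsilon_i$. These summands have norm at most $R$. Their variance matrix has norm at most $r$ and trace at most $r^2$. The intrinsic-dimension matrix Bernstein inequality [Mi; Tr, §7.3] then gives
$$\mathbb EZ=O\big(\sqrt{r\log r}+R\log r\big)=O_\gamma(\lambda).$$
Since $0\le f_v\le\theta$ and $\int f_v^2\,d\nu\le1$, Bousquet's inequality [Bo] gives, with probability at least $1-e^{-t}$,
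$$Z\le2\,\mathbb EZ+\sqrt{2t}+2t\theta=O_\gamma(\lambda).\tag{17}$$

By (3), the bias from truncation and clipping satisfies
$$0\le\int\langle x,v\rangle^2d\bar\nu-\int f_v\,d\nu\le\frac rR+\frac1\theta\le\frac rR+\sqrt t.\tag{18}$$

Since $\int xx^\top d\bar\nu=\sqrt n\,\Sigma/\sigma$, inequalities (16)–(18) yield
$$\|\widehat\Sigma-\Sigma\|\le\frac{\sigma}{\sqrt n}\,O_\gamma\Big(\lambda+\frac rR\Big).$$
Our choice of $R$ gives $\sqrt{tR}+r/R\le2(\sqrt r+(rt)^{1/3}+\sqrt t)$. Substitute the value of $A$ and rescale $\gamma$. ∎

## 7. The lower bound: proof of Theorem 2

Suppose such an estimator exists. We may assume $\gamma<(2a-1)/3$. Take
$$\rho=d^{-(2-a)/3},\qquad m=\lfloor d^{2(1+a)/3-\gamma}\rfloor,\qquad p=\frac m{2n}\le\frac12.$$
These parameters are in the range of PSV. They satisfy
$$\rho m\asymp d^{a-\gamma},\qquad\sqrt p\asymp d^{-\gamma/2}(dt)^{1/3}/\sqrt n.\tag{19}$$

Given the data (2), form $n$ vectors as follows. Draw independent $G_i\sim N(0,I)$ and $\xi_i\sim\mathrm{Bernoulli}(p)$. If $\xi_i=0$, put $X_i=G_i$. If $\xi_i=1$, put $X_i=G_i+p^{-1/4}y$, where $y$ is the next unused observation. The observations run out with probability $o(1)$. Up to this error in total variation, the $X_i$ are i.i.d. given $u$. Call their law $P_u$.

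Let $Q_u$ be the law obtained in the same way when the variables $\beta_i$ in (2) are $\mathrm{Bernoulli}(\rho^2)$, keeping the amplitude $\rho^{-1/2}$. Its covariance is
$$\Sigma_u=(1+\sqrt p)I-\sqrt p\,(1-\rho)\,uu^\top,$$
which lies between $I$ and $2I$.

Given $(\xi,\beta)$, a sample from $Q_u$ is a centered Gaussian with covariance at most $(1+\xi p^{-1/2}\rho^{-\beta})I$. Also $\mathbb E\,\xi p^{-1}\rho^{-2\beta}\le2$. Hence
$$\mathbb E_{Q_u}\langle X,v\rangle^4\le_{\rm sos}3(1+\sqrt2)^2\|v\|^4\le_{\rm sos}18\,(v^\top\Sigma_uv)^2.$$
So the guarantee of the estimator applies to $Q_u$. Let $\mathcal E$ be the event that $\|\widehat\Sigma-\Sigma_u\|>d^{-\gamma}(dt)^{1/3}/\sqrt n$. Then $Q_u^{\otimes n}(\mathcal E)\le e^{-t}$.

We transfer this bound to $P_u$. Let $J$ count the samples with $\xi=\beta=1$. On the space of latent variables, the likelihood ratio of $P_u^{\otimes n}$ to $Q_u^{\otimes n}$ is at most $\rho^{-J}$. Under $P_u^{\otimes n}$, the count $J$ is binomial with mean $\rho m/2\to\infty$. So $J\le\rho m$ with probability $1-o(1)$. By (19),
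$$P_u^{\otimes n}(\mathcal E)\le o(1)+\rho^{-\rho m}e^{-t}=o(1).$$

Thus, on the constructed data, $\|\widehat\Sigma-\Sigma_u\|=o(\sqrt p)$ with probability $1-o(1)$. The smallest eigenvalue of $\Sigma_u$ has eigenvector $u$ and is separated from the others by $\sqrt p(1-\rho)$. So the bottom eigenvector $\hat u$ of $\widehat\Sigma$ satisfies $|\langle\hat u,u\rangle|\to1$ in probability. This contradicts PSV. ∎

## References

[AZ] P. Abdalla, N. Zhivotovskiy. Covariance estimation: optimal dimension-free guarantees for adversarial corruption and heavy tails. *J. Eur. Math. Soc.* 28 (2026).

[BKS] B. Barak, J. Kelner, D. Steurer. Rounding sum-of-squares relaxations. STOC 2014.

[Bo] O. Bousquet. A Bennett concentration inequality and its application to suprema of empirical processes. *C. R. Math.* 334 (2002).

[CHKRT] Y. Cherapanamjeri, S. Hopkins, T. Kathuria, P. Raghavendra, N. Tripuraneni. Algorithms for heavy-tailed statistics: regression, covariance estimation, and beyond. STOC 2020; arXiv:1912.11071.

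[dlPM] V. de la Peña, S. Montgomery-Smith. Decoupling inequalities for the tail probabilities of multivariate U-statistics. *Ann. Probab.* 23 (1995).

[DHPT] I. Diakonikolas, S. Hopkins, A. Pensia, S. Tiegel. SoS certificates for sparse singular values and their applications: robust statistics, subspace distortion, and more. arXiv:2412.21203.

[HSS] S. Hopkins, J. Shi, D. Steurer. Tensor principal component analysis via sum-of-squares proofs. COLT 2015.

[HT] S. Hopkins, S. Tiegel. Algorithms with polynomially-improved approximation factors for the $2\to q$ norm, and applications. arXiv:2605.25303.

[LM] G. Lugosi, S. Mendelson. Robust multivariate mean estimation: the optimality of trimmed mean. *Ann. Statist.* 49 (2021).

[MaW] C. Mao, A. Wein. Optimal spectral recovery of a planted vector in a subspace. arXiv:2105.15081.

[Mi] S. Minsker. On some extensions of Bernstein's inequality for self-adjoint operators. *Statist. Probab. Lett.* 127 (2017).

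[MW] S. Minsker, X. Wei. Robust modifications of U-statistics and applications to covariance estimation problems. arXiv:1801.05565.

[MZ] S. Mendelson, N. Zhivotovskiy. Robust covariance estimation under $L_4$–$L_2$ norm equivalence. *Ann. Statist.* 48 (2020).

[OR] R. Oliveira, Z. Rico. Improved covariance estimation: optimal robustness and sub-Gaussian guarantees under heavy tails. *Ann. Statist.* 52 (2024).

[Pi] G. Pisier. An inequality for $p$-orthogonal sums in non-commutative $L_p$. *Illinois J. Math.* 44 (2000).

[Ta] M. Talagrand. Concentration of measure and isoperimetric inequalities in product spaces. *Publ. Math. IHÉS* 81 (1995).

[Tr] J. Tropp. An introduction to matrix concentration inequalities. *Found. Trends Mach. Learn.* 8 (2015).
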